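\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\numberwithin{equation}{section}
\def\TC{\operatorname{TC}}
\def\lg{\operatorname{lg}}
\def\Tot{\operatorname{Tot}}
\def\Ext{\operatorname{Ext}}
\def\Hom{\operatorname{Hom}}
\def\Z{\mathbb Z}
\def\F{\mathbb F}
\def\HF{H\mathbb F_2}
\def\a{\alpha}
\def\G{\Gamma}
\def\eps{\varepsilon}
\def\sm{\wedge}
\def\la{\langle}
\def\ra{\rangle}
\def\cA{\mathcal A}
\def\cD{\mathcal D}
\def\cO{\mathcal O}
\def\cR{\mathcal R}

\begin{document}
\title[Asymptotically sharp bounds]{Asymptotically sharp bounds for higher topological complexity of real projective space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For each $k\ge2$ we prove that
$\TC_k(RP^n)=kn-\bigl(\frac{2^{k+1}-2}k+o(1)\bigr)\log_2n$ for almost all $n$. Thus the lower bounds obtainable from $BP$ are asymptotically optimal. In particular, the immersion dimension of $RP^n$ is $2n-(6+o(1))\a(n)$ for almost all $n$, where $\a(n)$ is the binary digit sum.
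\end{abstract}
\maketitle

\section{Introduction and main results}

Farber's topological complexity \cite{F} counts, less one, the continuous rules needed to plan a motion between two points of a space. Rudyak \cite{R} extended it to motions through $k$ given points, obtaining invariants $\TC_k$. For real projective space $P^n$ one has $(k-1)n\le\TC_k(P^n)\le kn$ (\cite{5}), so the quantity to be found is
$$\delta_k(n)=kn-\TC_k(P^n).$$
By \cite{FTY}, $\TC_2(P^n)$ is the immersion dimension of $P^n$ when $n\ne1,3,7$. We write $\lg=\log_2$, $\a(n)$ for the number of binary 1's of $n$, $\nu(n)$ for its 2-exponent, and
$$\sigma_r=2^{r+1}-2=|v_r|.$$

For $k\ge3$, Davis found in \cite{Dz} the best bound on $\delta_k(n)$ given by mod-2 cohomology. In \cite{D} he used $BP$ to show that $\delta_k(2m)\le\sigma_k2^r$ under two conditions on binomial coefficients, and verified them for some families with $\a(m)=2^r+2$ or $2^r+3$. The general upper bounds for $\TC_k(P^n)$, $k\ge3$, that we know of improve on $kn$ only by a bounded amount; see \cite{CC}. For $k=2$, Milgram's immersions \cite{Mi} give $\delta_2(n)\ge\a(n)$, and Davis's nonimmersions \cite{D1} give roughly $\delta_2(n)\le6\a(n)$. The latter method was recently extended to lens spaces in \cite{Min}.

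We close these gaps asymptotically. Call a sequence of integers $n\to\infty$ \emph{normal} if, for each fixed $\theta\in(0,1]$, the fractional parts $\{n/2^s\}$ with $1\le s\le\theta\lg n$ become equidistributed in $[0,1]$. Each $\{n/2^s\}$ is determined to within $2^{-l}$ by $l$ consecutive digits of $n$. So Chebyshev's inequality and a diagonal argument give a normal sequence of natural density one.

\begin{thm}\label{main}
Fix $k\ge2$. Along every normal sequence, and hence for almost all $n$,
$$\TC_k(P^n)=kn-\Bigl(\frac{2^{k+1}-2}{k}+o(1)\Bigr)\lg n.$$
\end{thm}

For $k=2$ a much weaker hypothesis suffices.

\begin{thm}\label{imm}
Consider a sequence of integers $n$ for which there are positive integers $w=o(\a(n))$ such that $n$ has distance at least $\a(n)^2$ from every multiple of $2^w$. Then the immersion dimension of $P^n$ is
$$2n-(6+o(1))\,\a(n).$$
\end{thm}

A normal sequence satisfies this hypothesis and has $\a(n)\sim\frac12\lg n$, so Theorem \ref{imm} contains the case $k=2$ of Theorem \ref{main}. It shows that \cite{D1} is asymptotically sharp. It also disproves the formula $2n-2\a(n)+o(\a(n))$, recorded as a belief of the 1980's in \cite[\S1]{CGG}. Some hypothesis is needed, since $\delta_2(2^e-1)\le2e+O(1)$ by James \cite{J}.

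Our last result has no hypothesis on $n$. It determines the worst case up to an absolute constant factor.

\begin{thm}\label{all} Let $k\ge2$.
\begin{itemize}
\item[a.] For all $n\ge1$, $\ \delta_k(n)\le(2^{k+1}+8k)(\lg n+2^k)$.
\item[b.] As $e\to\infty$, $\ \delta_k(2^e-1)\ge(2^k-2-o(1))\,e$.
\end{itemize}
\end{thm}

All the proofs involve the set
$$\Lambda(n,D)=\{s\ge1:\ kn_s-(k-1)(2^s-1)>D\},\qquad n_s=n\bmod2^s.$$
The quantities $kn_s-(k-1)(2^s-1)$ are those in the cohomological formula of \cite{Dz}. Cohomology sees the largest of them, whereas $\delta_k(n)$ is typically governed by how many are positive. Note that $2^s\le2n$ for $s\in\Lambda(n,D)$ and $D\ge0$. Along a normal sequence, if $0\le D=O(\lg n)$, then for each fixed $\theta\in[0,1)$
\begin{equation}\label{count}
\#\{s\in\Lambda(n,D):s>\theta\lg n\}=\Bigl(\frac{1-\theta}k+o(1)\Bigr)\lg n.
\end{equation}

Section \ref{lower} proves the lower bounds for $\TC_k(P^n)$, by extending the main theorem of \cite{D}. Section \ref{upper} deduces the upper bounds from two results on a stable obstruction class. The first, proved in Section \ref{filtsec}, says that its Adams filtration is about $|\Lambda(n,D)|$ or more. The second, proved in Section \ref{vansec}, is a vanishing line of slope $1/\sigma_k$. Section \ref{numsec} compares the bounds and says what remains open.

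\section{Proofs of the lower bounds}\label{lower}

Put $d=2^k-1$. For $j\le k-2$ let $\Delta_j$ be the product of the $2^{k-j}$ forms $X_j+\sum_{l>j}\eps_lX_l$ with $\eps_l\in\{0,1\}$. Let
$$\Delta=\Delta_1\cdots\Delta_{k-2}\cdot X_{k-1}X_k(X_{k-1}-X_k).$$
This has degree $d$, and mod 2 it is the product of all nonzero linear forms. We compute in $\cO=\Z[X_1,\ldots,X_k]/(X_1^{m+1},\ldots,X_k^{m+1})$, and write $\la f\ra$ for the coefficient of $X_1^m\cdots X_k^m$ in $f$.

\begin{thm}\label{crit}
Let $\Pi=\prod_{j<k}(X_j-X_k)^{a_j}$, with $a_j\ge0$ and $\sum a_j=km-di$. Suppose that $2^{h_0}$ divides $\Pi$ in $\cO$, and that $\nu\la\Delta^i\Pi\ra=h_1<\infty$. If
$$i\ge h_1+d(h_1-h_0),$$
then $\TC_k(P^n)\ge2km-2di$ for all $n\ge2m$.
\end{thm}

The case $i=h_0=h_1=2^r$ is \cite[Thm 1.1]{D}. That proof uses the congruence $2\equiv v_k\Delta$ modulo higher filtration from \cite{SW,Ds}. We replace it by an exact equation, which lets us take $h_0<h_1$.

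\begin{proof}
By \cite[Thm 2.1]{D}, if $\Pi\ne0$ in $BP^*((P^n)^k)$, then $\TC_k(P^n)\ge2\sum a_j$. So it suffices to show that $\Pi\ne0$ in $E^0((P^{2m})^k)$, where $E$ is Morava $E$-theory of height $k$ over $\overline{\F}_2$. Let $W$ be the Witt ring of $\overline{\F}_2$, and $R=F((CP^\infty)^k_+,E)$. This is an even $E_\infty$ ring, and $\pi_0R=E^0[[X_1,\ldots,X_k]]$ is a regular local ring.

By Drinfeld \cite[Prop 4.3]{Dr}, the ring $\cD$ of full level-2 structures is a quotient of $\pi_0R$ which is regular local with parameters $X_1,\ldots,X_k$. Over $\cD$, the series $[2](X)$ is a unit times $\prod(X-X_\chi)$, where $X_\chi$ runs over the $2^k$ formal sums of subsets of the $X_j$. Comparing linear terms shows that 2 is a unit times $\prod_{\chi\ne0}X_\chi$. Hence
$$\cD=W[[X_1,\ldots,X_k]]/(2-\omega),\qquad \omega=u\Delta+\text{terms of higher degree},$$
with $u\in W^\times$.

The ring $\cD/(X_1^{m+1},\ldots,X_k^{m+1})$ is a quotient of $\pi_0R$ by a regular sequence. It is therefore $\pi_0$ of an even $R$-module $Q$ with a unital product (\cite[V.4]{EKMM}). The ideal $(X^{m+1},[2](X))$ of $E^0[[X]]$ has two generators and one free syzygy. So $F(P^{2m}_+,E)$ has cells of dimensions $0,1,1,2$ as a module over $F(CP^\infty_+,E)$. Since $Q$ is even, for each variable $X_j$ the unit extends to a module map $F(P^{2m}_+,E)\to Q$. Multiplying these $k$ maps gives a homomorphism $E^0((P^{2m})^k)\to\pi_0Q$ which sends each polynomial to itself.

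Suppose then that $\Pi$ is divisible by $2-\omega$ in $\cO\otimes W$. For every monomial $g$ we have
\begin{equation}\label{integral}
\sum_{s\ge0}2^{-s-1}\la g\,\omega^s\Pi\ra\in W.
\end{equation}
For $0\le l\le i$, let $\phi(l)$ be the least 2-exponent of a coefficient of $\Delta^l\Pi\in\cO$. Then $\phi$ is nondecreasing, $\phi(0)\ge h_0$, and $\phi(i)=h_1$. Take the least $l$ which maximizes $l-2^k\phi(l)$. It satisfies
$$l-\phi(l)\ge i-2^kh_1+dh_0\ge0.$$
Choose $g$ with $\nu\la g\Delta^l\Pi\ra=\phi(l)$. The terms of (\ref{integral}) with $s>l$ vanish for degree reasons, and the term $s=l$ has exponent $\phi(l)-l-1<0$.

If $s=l-b$ with $b\ge1$, only the part of $\omega^s$ of degree $dl$ contributes. In that part at most $db$ factors differ from $u\Delta$, so it is divisible by $\Delta^{l'}$, where $l'=\max(0,l-2^kb)$. The choice of $l$ gives $\phi(l')>\phi(l)-b$. Thus this term has larger exponent than the term $s=l$, contradicting (\ref{integral}).
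\end{proof}

We will often use Kummer's theorem that $\nu\binom{x+y}x$ is the number of carries in adding $x$ and $y$. The simplest choice of exponents is
\begin{equation}\label{simple}
a_j=m-2^{k-j}i\quad(j\le k-2),\qquad a_{k-1}=2m-3i.
\end{equation}
Taking leading coefficients in $X_1,\ldots,X_{k-2}$ in turn gives $\la\Delta^i\Pi\ra=\pm\binom{2m-2i}{m-i}$, so $h_1=\a(m-i)$. Each coefficient of $\Pi\in\cO$ is a multiple of some $\binom{2m-3i}{m-c}$ with $0\le c\le3i$.

\begin{proof}[Proof of Theorem \ref{all}(a)]
Let $i=\lfloor\lg n\rfloor+d$. Since $\delta_k(n)\le n$, we may assume $n\ge(2^k+10)i$. Let $q$ be the 2-power with $2i<q\le4i$, and let $m=qA+i$ be maximal with $2m\le n$. Then $A\ge1$ and $n-2m<8i$.

Use (\ref{simple}), so that $h_1=\a(A)$. The numbers $m-c$ and $m-3i+c$ have quotients $\{A,A-1\}$ or $\{A-1,A-1\}$ on division by $q$. In either case their sum has at least $\a(A)-1$ carries, so we may take $h_0=h_1-1$. Theorem \ref{crit} gives $\delta_k(n)\le8ki+2di$.
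\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{imm}]
Use (\ref{simple}) with $k=2$, $m=\lfloor n/2\rfloor$ and $i=\a(n)+4w$. For large $n$, all of $m-3i,\ldots,m$ have the same digits in positions $\ge w-1$. Let $h_0\le\a(n)$ be the number of 1's there. Then $2^{h_0}$ divides $\Pi$, and $h_1\le h_0+w$. Hence $\delta_2(n)\le6i+2$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{main}]
Let $e=\lg n$ and $m=\lfloor n/2\rfloor$, and fix a small $\eps>0$. By normality, for large $n$ there are $w\in[\eps e,2\eps e]$ and $p\in[4\eps e,5\eps e]$ with
$$\{m/2^w\}\in[\tfrac18,\tfrac14),\qquad\{m/2^p\}<\tfrac12.$$
Write $m=qA+\rho$, with $q=2^p$ and $0\le\rho<q/2$. Choose $B_1,\ldots,B_{k-1}$ for $A$ as in Lemma \ref{digits} below, and put $b=qB_{k-1}+\rho$. Let $i=|\Lambda(A,0)|+p+2^kw$, which is $(\frac1k+O(\eps))e$ by normality. With $e_j=2^{k-j}i$, set
$$a_j=m-e_j+qB_j\quad(j\le k-2),\qquad a_{k-1}=m+b-3i.$$
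These have sum $km-di$.

Let $h$ be the number of carries into positions $\ge w$ in the addition $m+b$. Since $2\rho<q$, we have $h\le|\Lambda(A,0)|+p$. Changing $m$ and $b$ by $O(i)$ does not affect these carries, by the choice of $w$. Every coefficient of $\Pi\in\cO$ is a multiple of some $\binom{a_{k-1}}{m-c}$ with $0\le c\le di$. So we may take $h_0=h$.

Now expand $\Delta^i$ in monomials $\prod_{j\le k-2}X_j^{e_j-s_j}$. The term with all $s_j=0$ contributes
$$\pm\binom{m+b-2i}{m-i}\prod_{j\le k-2}\binom{a_j}{qB_j}$$
to $\la\Delta^i\Pi\ra$. The factors in the product are odd, so this has exponent at most $h+w$.

In any other term, the first nonzero $s_j$ satisfies $0<s_j\le e_j$. That term contributes a sum of multiples of numbers $\binom{a_j}{qB_j-s_j}\binom{a_{k-1}}{m-c}$. The first factor is zero, or else adding $m-e_j+s_j$ and $qB_j-s_j$ produces a carry into each of the positions $w,\ldots,p$. So the exponent is at least $h+p-w+1>h+w$.

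Thus $h_1\le h+w$. Theorem \ref{crit} applies, and $\delta_k(n)\le k+2di=(\sigma_k/k+O(\eps))e$.
\end{proof}

It remains to supply the numbers $B_j$.

\begin{lem}\label{digits}
Each $A\ge0$ is a sum of nonnegative integers $B_1,\ldots,B_{k-1}$ such that $\binom{A+B_j}A$ is odd for $j\le k-2$ and $\nu\binom{A+B_{k-1}}A=|\Lambda(A,0)|$.
\end{lem}

\begin{proof}
Let $\Lambda=\Lambda(A,0)$ and $Z_s=2^s-1-A_s$, so that $s\in\Lambda$ iff $A_s>(k-1)Z_s$. We choose digits from the top down. We require that $r_s=A-\sum_j2^s\lfloor B_j/2^s\rfloor$ equal $A_s$ if $s\in\Lambda$, and lie in $[0,(k-1)Z_s]$ otherwise. This holds for large $s$.

Suppose that digit $s$ of $A$ is 1. If $s+1\in\Lambda$, put a 1 in position $s$ of $B_{k-1}$ only. If not, then $s\notin\Lambda$, and we put no 1's in this position.

Suppose that digit $s$ of $A$ is 0. Then $s+1\notin\Lambda$. Write $r_{s+1}=A_s+u2^s$, and put a 1 in position $s$ of $B_1,\ldots,B_{\min(u,k-1)}$. If $s\in\Lambda$, the bound on $r_{s+1}$ forces $u\le k-2$, so $B_{k-1}$ is not used.

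In each case the requirement passes from $r_{s+1}$ to $r_s$, and so $r_0=0$. For $j\le k-2$, the 1's of $B_j$ lie at 0's of $A$. By upward induction, $A+B_{k-1}$ has a carry into position $s$ exactly when $s\in\Lambda$.
\end{proof}

\section{Proofs of the upper bounds}\label{upper}

Let $\G=(\Z/2)^k$ act on $(S^n)^k$, and let $G$ be its quotient by the diagonal subgroup. Let $L$ be the real character of $\G$ given by the last coordinate, and $H_i$ the product of the $i$th and last coordinate characters, $1\le i<k$. The $H_i$ generate the characters of $G$. We call the other $2^{k-1}$ characters of $\G$ \emph{odd}. For an elementary abelian 2-group $E$, let $\rho_E$ be the sum of its nontrivial characters.

A $\G$-spectrum means a spectrum with $\G$-action, and \emph{$b$-connective} means that $\pi_i=0$ for $i<b$. The Euler class of a representation $V$ is the inclusion $a_V:S^0\to S^V$. We ignore the units which arise from permuting sphere coordinates.

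Let $W_0$ be a multiple of $L$. For $1\le i<k$, let $W_i$ be a sum of characters, each of which is $H_i$ times a product of some of $L,H_1,\ldots,H_{i-1}$. Then $\G$ acts freely on $M=\prod S(W_i)$. With $W=\bigoplus W_i$, Atiyah duality gives
\begin{equation}\label{dual}
F(M_+,Y)^{h\G}\simeq(M_+\sm S^{k-W}\sm Y)_{h\G}
\end{equation}
for every $Y$. Taking $Y=S^0$ and collapsing $M$, the class $1$ yields a class
$$[W_0,\ldots,W_{k-1}]\in\pi_0(S^{k-W})_{h\G}.$$
Each nontrivial character $\chi$ may be added to exactly one $W_i$. Since $S(W_i)$ is the zero set of a section of $\chi$ over $S(W_i\oplus\chi)$,
\begin{equation}\label{div}
a_\chi[\ldots,W_i\oplus\chi,\ldots]=[\ldots,W_i,\ldots].
\end{equation}

Fix $\delta$ with $1\le\delta<n$, and put $t=kn-\delta$ and $N=n+1$. Let $Y$ be the unreduced suspension of the join $G^{*(t+1)}$, and $a_Y:S^0\to Y$ the inclusion of the poles. The $\G$-spectrum
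$$Z=S^{k-NL-\sum N\cdot LH_i}\sm Y$$
is $(1-\delta)$-connective. For a representation $V$ of $G$ without trivial summand, write $V=\bigoplus V_i$ according to the last $H_i$ involved in each character. Set
$$X(V)=(S^{-V}\sm Z)_{h\G},\qquad o(V)=a_Y[NL,\,N\!\cdot\!LH_1\oplus V_1,\ldots,N\!\cdot\!LH_{k-1}\oplus V_{k-1}].$$
Then $o(V)\in\pi_0X(V)$, and $a_Vo(V)=o(0)$ by (\ref{div}).

\begin{prop}\label{obs}
If $o(0)$ vanishes 2-locally, then $\delta_k(n)\ge\delta$.
\end{prop}

\begin{proof}
By (\ref{div}), $o(0)$ is divisible by $a_L$, which is null after inverting 2. Hence $o(0)=0$ integrally. For $M=(S^n)^k$ the map $M\to*$ is $n$-connected and $\delta<n$. So (\ref{dual}) shows that $a_Y$ vanishes in the equivariant stable cohomotopy of $M$.

This class is the stable Euler class of the bundle over $(P^n)^k$ with fibre $G^{*(t+1)}$. A fibration with $(t-1)$-connected fibre, over a complex of dimension at most $2t-1$, has a section if its stable Euler class vanishes (\cite[\S3]{KW}). So this bundle has a section.

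The bundle is the $(t+1)$-fold fibrewise join of the $G$-cover of $(P^n)^k$. The path fibration defining $\TC_k(P^n)$ maps to that cover (\cite{5}), and on fibres this is the $(n-1)$-connected map $(\Omega P^n)^{k-1}\to G$. The induced map of $(t+1)$-fold joins is $(t+n-1)$-connected, and $kn\le t+n-1$. Therefore the section lifts, and $\TC_k(P^n)\le t$.
\end{proof}

From now on all spectra are 2-local. Let $I$ be the fibre of $S\to\HF$ and $I^j$ its $j$th smash power. For a subgroup $C$ of index 2, let $[\G/C]\in\pi_0S^{h\G}$ be the Burnside class. The next two theorems are proved in Sections \ref{filtsec} and \ref{vansec}.

\begin{thm}\label{filt}
Let $D\ge\delta+\dim V$, $\ 2^\kappa>2D$, and $\Lambda=\Lambda(n,D)$.
\begin{itemize}
\item[a.] If $j\le\min(D,|\Lambda|-\kappa)$, then $o(V)$ maps to zero in $\pi_0(S/I^j\sm X(V))$.
\item[b.] Let $\mu\ge1$, $\ 1\le j\le j'\le D$, and $j\le|\Lambda|-\kappa-\mu$. Suppose that at least $\mu$ elements of $\Lambda$ are $\ge j'+\kappa+\mu+\lg j'$. Then the image of $o(V)$ in $\pi_0(S/I^{j'}\sm X(V))$ is $2^\mu y$, where $y$ maps to zero in $\pi_0(S/I^j\sm X(V))$ and is annihilated by every $[\G/C]$.
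\end{itemize}
\end{thm}

\begin{thm}\label{van}
Let $E$ be a quotient of $\G$ of rank $r\ge1$, and let $\eps>0$. Suppose that $j$ is sufficiently large in terms of $r$ and $\eps$, and that $\eps j\le c\le j$. Then for every $b$-connective $\G$-spectrum $Z'$, the map
$$\pi_i(I^j\sm S^{-c\rho_E}\sm Z')_{h\G}\longrightarrow\pi_i(I^{j-c}\sm Z')_{h\G}$$
induced by $a_{c\rho_E}$ is zero when $i-b<\sigma_rj-2^{r+1}c$.
\end{thm}

In the following three proofs, $\eps>0$ is small and fixed, $n$ is large, and $\kappa=\lceil\lg D\rceil+2$. In each we show that $o(0)=0$, apply Proposition \ref{obs}, and let $\eps\to0$.

\begin{proof}[Proof of Theorem \ref{all}(b)]
Take $n=2^e-1$, $c=\lfloor\eps e\rfloor$, $j=e-c$, $\delta=\sigma_{k-1}j-2^kc$, $V=c\rho_G$, and $D=2^ke$. Then $|\Lambda(n,D)|\ge e-O(\lg e)$. By Theorem \ref{filt}(a), $o(V)$ lifts to $I^j\sm X(V)$. Theorem \ref{van} with $E=G$ gives $o(0)=0$.
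\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{imm}]
Let $\a=\a(n)$, $c=\lfloor\eps\a\rfloor$, $j=\a-c$, $\delta=6j-8c$, and $D=10\a$. Here $\rho_\G=L\oplus LH_1\oplus H_1$. Let $o'$ be the class $o(cH_1)$ formed with $n+c$ in place of $n$ and the same $t$. Then
$$o'\in\pi_0(S^{-c\rho_\G}\sm Z)_{h\G},\qquad a_{c\rho_\G}o'=o(0).$$
If $s>w$ and digit $s-1$ of $n$ is 1, then $(n+c)_s\ge2^{s-1}+\a^2$, so $s\in\Lambda(n+c,D)$. Hence $|\Lambda(n+c,D)|\ge\a-w$. By Theorem \ref{filt}(a), $o'$ has Adams filtration at least $j$. Theorem \ref{van} with $E=\G$ gives $o(0)=0$.
\end{proof}

When $k\ge3$ there are odd characters other than the coordinate characters, and we cannot divide by their Euler classes by changing $n$. Part (b) of Theorem \ref{filt} is designed to get around this.

\begin{proof}[Proof of the upper bound in Theorem \ref{main}]
We may assume $k\ge3$. Let $e=\lg n$, and put
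\begin{gather*}
c=\lfloor\eps e\rfloor,\quad U=c\rho_G,\quad\mu=2^{k-1}c,\quad j=\lfloor e/k\rfloor-2\mu,\quad j'=\lfloor0.8e\rfloor,\\
\delta=\sigma_kj-2^{k+1}c,\qquad D=\lceil\sigma_ke\rceil.
\end{gather*}
By (\ref{count}), Theorem \ref{filt}(b) applies with $V=3U$. It gives $y_1\in\pi_0(S/I^{j'}\sm X(3U))$.

Since $\sigma_k/k\le\frac79\sigma_{k-1}$ and $\frac79<0.8$, Theorem \ref{van} with $E=G$ shows that both maps
\begin{align*}
\pi_{-1}(I^{j'}\sm X(3U))&\to\pi_{-1}(I^{j'-c}\sm X(2U)),\\
\pi_0(I^{j'-c}\sm X(2U))&\to\pi_0X(U)
\end{align*}
are zero. The first kills the boundary of $y_1$. So the image of $a_Uy_1$ in $\pi_0(S/I^{j'-c}\sm X(2U))$ lifts to some $y_2\in\pi_0X(2U)$. The classes $2^\mu y_2-o(2U)$ and $[\G/C]y_2$ lift to $I^{j'-c}\sm X(2U)$, so the second map kills them. Thus $y=a_Uy_2\in\pi_0X(U)$ satisfies
$$2^\mu y=o(U),\qquad[\G/C]y=0\ \text{ for all }C,$$
and $y$ lifts to some $\tilde y\in\pi_0(I^j\sm X(U))$.

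Let $\chi$ be an odd character, with kernel $C$. The class $2-[\G/C]$ restricts to zero on $C$. Hence it equals $a_\chi\eta_\chi$ for some $\eta_\chi:S^0\to S^{-\chi}$. Consider
$$\Bigl(\prod_{\chi\text{ odd}}\eta_\chi^c\Bigr)\tilde y\in\pi_0(I^j\sm S^{-c\rho_\G}\sm Z)_{h\G}.$$
Its image in $\pi_0Z_{h\G}$ is $a_U\prod(2-[\G/C])^cy=2^\mu a_Uy=o(0)$. This is zero by Theorem \ref{van} with $E=\G$.
\end{proof}

\section{The Adams filtration of the obstruction}\label{filtsec}

In this section we prove Theorem \ref{filt}. That such obstructions are measured by 2-exponents of binomial coefficients is familiar from $bo$-primary obstruction theory \cite{DM}. We need a version for the sphere. The device of lifting $2$-power powers up an Adams tower is familiar from \cite{HS}.

Recall that $S/I^j\simeq\Tot_{j-1}(\HF)^{\sm\bullet+1}$ (\cite[Prop 2.14]{MNN}). Put
$$A^s=\tau_{\le2D}(\HF)^{\sm s+1},\qquad R_j=\Tot_{j-1}A^\bullet,$$
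with $R_j=0$ for $j\le0$. The $R_j$ form a tower of $E_\infty$ rings, and $R_1=\HF$. The fibre of $R_{j+1}\to R_j$ is $\Omega^j\bar A^j$, where $\bar A^j$ is the normalized term, a $j$-connective $\HF$-module with finitely many nonzero homotopy groups.

For $j\le D$ the fibre of $S/I^j\to R_j$ is $(D+2)$-connective, and $X(V)$ is $(1-D)$-connective. So we may replace $S/I^j$ by $R_j$ in Theorem \ref{filt}.

In any $R_j$-homology or $R_j$-cohomology group, let $F^i$ be the subgroup of classes which vanish in $R_i$. It is zero for $i\ge j$. The Alexander--Whitney deformation of the diagonal of the cosimplicial simplex shows that $F^iF^{i'}\subset F^{i+i'}$, for both cup and cap products. Also $2\in F^1$. Write $\iota_p(u)=p-\min(\nu(u),p)$ for $0\le u\le2^p$.

\begin{lem}\label{frob}
Let $H=H_i$, $j\ge1$, and $p\ge j+\kappa$. In the twisted $R_j$-cohomology of $B\G$,
$$a_{LH}^{2^p}=\sum_{u=0}^{2^p}c_u\,a_L^ua_H^{2^p-u}\qquad\text{with }c_u\in F^{\iota_p(u)}.$$
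If $p\ge j+\kappa+\mu+\lg j$, we may arrange that $c_u\in2^aF^{\iota_p(u)-a}$ for all $0\le a\le\min(\mu,\iota_p(u))$.
\end{lem}

\begin{proof}
Let $T$ be the 2-torus, with coordinate complex characters $\ell$ and $h$. Let $x,y,z$ be the Euler classes of $\ell,h,\ell h$. The groups $\pi_0(R_j\sm S^{W})^{hT}$, for integral combinations $W$ of $\ell,h,\ell h$, form a graded ring $\cR_j$. It is strictly commutative because unitary groups are connected. We need three facts.

(i) \emph{If $c\in\cR_1$, then $c^{2^\kappa}$ lifts to $\cR_2$.} The obstruction to lifting $c$ is the difference $d^0c-d^1c$ of its cofaces. This comes from $\tau_{\ge1}A^1$, so its $2^\kappa$th power is zero. In characteristic 2, that power is the obstruction for $c^{2^\kappa}$.

(ii) \emph{If $j\ge2$ and $c\in\cR_j$, then $2c$ and $c^2$ lift to $\cR_{j+1}$.} The map $R_{j+1}\to R_j$ is a pullback of a ring map $A^j\to P$, where $P$ is the usual matching object. Evaluation at a vertex splits $P$ as $A^j\vee\Omega^{j-1}\bar A^j$. Products of classes in the second summand vanish, because $S^{j-1}$ is a suspension. So the image of $c$ is $c'+c''$ in a ring of characteristic 2, with $c'$ from $A^j$ and $(c'')^2=0$. Both $2c$ and $c^2$ then map into the image of $A^j$.

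(iii) \emph{A class of degree $2^p\ell h$ in $\cR_{j+1}$ which vanishes in $\cR_j$ equals $\sum c_ux^uy^{2^p-u}$ with all $c_u\in F^j$.} It comes from the connective $\HF$-module $\Omega^j\bar A^j$. By the Thom isomorphism it is a finite combination of monomials in $x$ and $y$ of degree at least $2^p$.

We claim that for $p\ge\kappa$ and $j=p-\kappa+2$,
$$z^{2^p}=\sum c_ux^uy^{2^p-u}\quad\text{in }\cR_j,\qquad c_u\in F^{\min(\iota_p(u),\,j-1)}.$$
In $\cR_1$ we have $z=cx+c'y$, where $c$ and $c'$ are Thom classes. So (i) and (iii) give the case $p=\kappa$.

For the inductive step, square the equation. We have
$$\iota_{p+1}(2u)=\iota_p(u),\qquad\iota_{p+1}(u+u')\le1+\max(\iota_p(u),\iota_p(u')),$$
and $(F^{j-1})^2\subset F^j$. Thus $c_u^2$ lies in $F^{\min(\iota_{p+1}(2u),j)}$, and $2c_uc_{u'}$ lies in $F^{\min(\iota_{p+1}(u+u'),j)}$. Lift these coefficients to $\cR_{j+1}$ by (ii), and correct the equation by (iii). This proves the claim. Pulling back to $\G$, so that $x,y,z$ become $a_L^2,a_H^2,a_{LH}^2$, gives the first assertion.

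For the second, raise the expansion for $b=j+\kappa$ to the power $2^{p-b}$. Consider a term of the multinomial expansion in which $c_u$ occurs $e_u$ times. Let $u^*=\sum ue_u$, and let $\gamma$ be the least $\nu(e_u)$. If only $u=0$ and $u=2^b$ occur, the multinomial coefficient has exponent $\iota_p(u^*)$, as required.

Otherwise some $c_u\in F^1$ occurs, and the term is zero unless $e_u<j$. Hence $\gamma<\lg j$, and the multinomial coefficient has exponent at least $p-b-\gamma\ge\mu$. The product of the $c_u$ lies in $F^\iota$, where $\iota$ is the largest $\iota_b(u)$ which occurs. Since $\nu(u^*)\ge\gamma+b-\iota$, we have $(p-b-\gamma)+\iota\ge\iota_p(u^*)$. So this term also has the required form.
\end{proof}

\begin{proof}[Proof of Theorem \ref{filt}]
Choose a 2-power $Q\ge2N$ such that $Q$ times the Hopf bundle over $P^n$ is trivial. Let
$$\xi=[NL,\,Q\!\cdot\!LH_1\oplus V_1,\ldots,Q\!\cdot\!LH_{k-1}\oplus V_{k-1}].$$
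Let $u$, $v_i$, $w_i$ be nonnegative integers with $v_i+w_i\le Q-N$ and $u+\sum(v_i+w_i)=(k-1)(Q-N)$. Put
$$T(u,v,w)=a_Y\,a_L^u\prod_ia_{H_i}^{v_i}a_{LH_i}^{w_i}\cdot\xi.$$
By (\ref{div}), $o(V)$ is the case $u=0$, $v=0$, and $w_i=Q-N$ for all $i$.

We first show that
\begin{equation}\label{zero}
T(u,v,w)=0\quad\text{if }u>n\text{ or }n-u\ge D+\textstyle\sum w_i.
\end{equation}
By the choice of $Q$, the manifold defining $\xi$ is equivariantly diffeomorphic to $S(NL)\times\Sigma$, where $\Sigma=\prod S(QH_i\oplus V_i)$ is a free $G$-manifold. On the first factor, $a_L^{n+1}=0$. On the second, $a_Y\prod a_{H_i}^{v_i}$ is the pushforward of $a_Y$ from $\prod S((Q-v_i)H_i\oplus V_i)$. This free $G$-manifold has dimension $(k-1)n+\dim V+u+\sum w_i$. If that is at most $t$, the manifold maps equivariantly to $G^{*(t+1)}$, and $a_Y$ vanishes on it. This proves (\ref{zero}).

Define
$$B(u,w)=\bigl\{s\ge1:\ ((n-u)\bmod2^s)>D+\textstyle\sum_i(w_i\bmod2^s)\bigr\}.$$
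For the parameters of $o(V)$ this set contains $\Lambda$, since $(Q-N)\bmod2^s=2^s-1-n_s$ when $2^s\le Q$. By (\ref{zero}),
\begin{equation}\label{top}
T(u,v,w)=0\quad\text{if }2^s>\max w_i\text{ for some }s\in B(u,w).
\end{equation}

Suppose that digit $p$ of some $w_i$ is 1, and that we apply Lemma \ref{frob} to the factor $a_{LH_i}^{2^p}$. The term with coefficient $c_{u'}$ has $u$ increased by $u'$ and $w_i$ decreased by $2^p$. We claim that
\begin{equation}\label{loss}
\text{at most }\iota_p(u')\text{ elements of }B(u,w)\text{ are lost.}
\end{equation}
For $s\le p-\iota_p(u')$, neither side of the defining inequality changes. For $s>p$ in $B(u,w)$, the left side decreases by $u'\le2^p$ and the right side by $2^p$. This proves (\ref{loss}).

We now show, by induction on $\sum w_i$, that
\begin{equation}\label{ind}
T(u,v,w)\text{ vanishes in }R_j\text{-homology if }j\le|B(u,w)|-\kappa.
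\end{equation}
We may assume $j\ge1$. By (\ref{top}) we may also assume that $B(u,w)\subset[1,p]$, where $p$ is the highest digit of the largest $w_i$. Then $p\ge j+\kappa$, so Lemma \ref{frob} applies to this digit. Each resulting term is a class in $F^{\iota}$ times a class $T$ which lies in $F^{j-\iota}$, by (\ref{loss}) and induction. So each term vanishes. This proves (\ref{ind}) and part (a).

For (b), work in $R_{j'}$. Apply the second form of Lemma \ref{frob} to every digit $p\ge j'+\kappa+\mu+\lg j'$ of every $w_i$. Consider a resulting term, and let $\iota$ be the sum of the numbers $\iota_p(u')$ for its coefficients. If its class $T$ is nonzero, then by (\ref{top}) all elements of $\Lambda$ which are $\ge j'+\kappa+\mu+\lg j'$ have been lost. So $\iota\ge\mu$ by (\ref{loss}).

The term therefore equals $2^\mu cT$ with $c\in F^{\iota-\mu}$. By (\ref{loss}) and (\ref{ind}), $T\in F^{|\Lambda|-\iota-\kappa}$, so $cT\in F^j$. Let $y$ be the sum of the classes $cT$. Finally, if $C=\ker\chi$, then $[\G/C]a_\chi=0$, and $\xi$ is divisible by $a_\chi$ by (\ref{div}). Hence $[\G/C]y=0$.
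\end{proof}

\section{A vanishing line implied by nilpotence}\label{vansec}

In this section we prove Theorem \ref{van}. Let $f(d)$ be the least $m$ such that, in every connective 2-local spectrum, all homotopy classes of degree $<d$ and $MU$-Adams filtration $\ge m$ are zero. We use the nilpotence theorem \cite{DHS} in the following form, due to Hopkins and Smith (see \cite[Thm 3.30]{Ma} and \cite[App.~B]{BHS}):
\begin{equation}\label{nil}
f(d)=o(d).
\end{equation}
The idea of combining (\ref{nil}) with mod-2 Adams filtration comes from \cite[App.~B]{BHS}. The Vandermonde argument below is of a kind standard in Tate blueshift; compare \cite{HKR}.

Let $V_0=r2^r\rho_E$ and $K=(S^{-V_0})_{hE}$, and let $K\to S$ be induced by $a_{V_0}$.

\begin{lem}\label{step}
There is a constant $C$, depending only on $r$, such that for all $j\ge1$ the map $I^j\sm MU\sm K\to I^{j-1}\sm MU$ factors through a $(\sigma_rj-C)$-connective spectrum.
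\end{lem}

\begin{proof}
Let $\cA=F(BE_+,MU)$. For each character $\chi$ of $E$, let $x_\chi\in\pi_*\cA$ be the first Chern class of $\chi\otimes\mathbb C$. By Weierstrass division,
$$[2](X)=g(X)\prod_\chi(X-x_\chi)+\beta(X),\qquad\deg\beta<2^r.$$
Since $\beta(x_\chi)=0$ for all $\chi$, the coefficients of $\beta$ are annihilated by the Vandermonde determinant $\theta$ of the $x_\chi$. Each $x_\chi-x_{\chi'}$ is a unit times $x_{\chi\chi'}$. So $\theta^r$ is a unit times the $MU$-Euler class of $V_0$.

For $0\le l<r$, let $f_l$ be the coefficient of $X^{2^l}$ in $\beta$. Its restriction to a point is the coefficient of $X^{2^l}$ in $[2](X)$, which we take as $v_l$. As $\theta f_l=0$, multiplication by $\theta$ extends to an $\cA$-module map $\cA/f_l\to\cA$; we omit suspensions. Smashing these maps over $\cA$ extends $\theta^r$ over $\cA/(f_0,\ldots,f_{r-1})$. Apply $\Hom_\cA(-,MU\sm BE_+)$ and use the Thom isomorphism. This shows that $MU\sm K\to MU$ factors through
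$$\Phi=\Hom_\cA(\cA/(f_0,\ldots,f_{r-1}),\,MU\sm BE_+).$$

The skeleta of $BE=(P^\infty)^r$ filter $\Phi$. The filtration quotients are finite wedges of suspensions of $MU/(v_0,\ldots,v_{r-1})$, in degrees bounded below and tending to infinity. The 2-series is zero over $\pi_*(\HF\sm MU)$, so the $f_l$ vanish in the $\HF\sm MU$-cohomology of $BE$. Hence $H_*\Phi$ has the same Poincar\'e series as the homology of the associated graded spectrum. So $H^*\Phi$ is filtered by suspensions of $H^*(MU/(v_0,\ldots,v_{r-1}))$.

The Adams $E_2$-term of $MU$ is polynomial on classes of filtration 0 and classes $q_l$ of filtration 1 and stem $\sigma_l$, for $l\ge0$. The element $v_l$ is detected by $q_l$ modulo $(q_0,\ldots,q_{l-1})$. So the $E_2$-term of $MU/(v_0,\ldots,v_{r-1})$ is the quotient by $(q_0,\ldots,q_{r-1})$. It follows that $\Ext^{s,t}(H^*\Phi,\F_2)=0$ for $t-s<\sigma_rs-C$, for some $C$. Thus the $j$th stage $\Phi_j$ of a minimal Adams resolution of $\Phi$ is $(\sigma_rj-C)$-connective.

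There are maps of Adams resolutions $I^j\sm\Phi\to\Phi_j\to I^j\sm\Phi$ over $\Phi$. Two maps of Adams resolutions over the same map agree after projecting down one stage. Therefore $I^j\sm\Phi\to I^{j-1}\sm\Phi$ factors through $\Phi_j$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{van}]
Let $m=\lfloor c/(r2^r)\rfloor$ and $d=\sigma_rj-2^{r+1}c$. We may assume $d>0$. For large $j$ we have $m\ge f(d)$ by (\ref{nil}), and
$$d\le\sigma_r(j-m)-C-m\dim V_0.$$
Put $X_s=I^{j-s}\sm K^{\sm(m-s)}$, giving maps $X_0\to X_1\to\cdots\to X_m=I^{j-m}$. The spectrum $K$ is $(-\dim V_0)$-connective. So by Lemma \ref{step}, each map $MU\sm X_s\to MU\sm X_{s+1}$ factors through a $d$-connective spectrum.

Let $J$ be the fibre of $S\to MU$, which is connective. Let $X'$ be a finite $(d-1)$-skeleton of $X_0$. Suppose that $X'\to X_s$ has been lifted to $J^s\sm X_s$. The composite
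$$X'\to J^s\sm X_{s+1}\to MU\sm J^s\sm X_{s+1}$$
factors through a $d$-connective spectrum, so it is null. Hence $X'\to X_{s+1}$ lifts to $J^{s+1}\sm X_{s+1}$.

Thus $X'\to I^{j-m}$ has $MU$-Adams filtration at least $m$. It is an element of $\pi_0$ of the $(1-d)$-connective spectrum $F(X',I^{j-m})$, and so it vanishes because $m\ge f(d)$. Therefore $X_0\to I^{j-m}$ factors through the $d$-connective spectrum $X_0/X'$.

The equivariant map $I^j\sm S^{-c\rho_E}\to I^{j-c}$ factors as
$$I^j\sm S^{-c\rho_E}\to I^j\sm S^{-mV_0}\to I^j\sm K^{\sm m}=X_0\to I^{j-m}\to I^{j-c},$$
where the last three spectra have trivial action. After smashing with $Z'$ and taking homotopy orbits, it factors through a $(b+d)$-connective spectrum.
\end{proof}

\section{Numerical results}\label{numsec}

Table \ref{T} lists the coefficient of $\lg n$ in $\delta_k(n)$ for almost all $n$, and the interval in which Theorem \ref{all} places $\limsup\delta_k(n)/\lg n$. By contrast, for $k\ge3$ the formula of \cite{Dz} shows that along a normal sequence, mod-2 cohomology gives only $\delta_k(n)\le n^{1-o(1)}$.

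\begin{table}[h]
\caption{The coefficient of $\lg n$ in $\delta_k(n)$}\label{T}
\begin{tabular}{c|cc}
$k$&almost all $n$&worst case\\ \hline
$2$&$3$&$[2,24]$\\
$3$&$14/3$&$[6,40]$\\
$4$&$15/2$&$[14,64]$\\
$5$&$62/5$&$[30,104]$\\
$6$&$21$&$[62,176]$
\end{tabular}
\end{table}

Two questions remain. The error terms in our upper bounds for $\TC_k(P^n)$ depend on (\ref{nil}), and we give no rate for them. Also, we have not found the constant for $n=2^e-1$ when $k\ge3$. For $k=2$, Theorem \ref{all}(b) matches James's nonimmersion theorem. This suggests that $\delta_k(2^e-1)\sim(2^k-2)e$ for every $k$, but we have proved only one of the two inequalities.

\end{document}
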